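\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\av}{\operatorname{av}}
\newcommand{\sfd}{\mathsf d}
\newcommand{\sfM}{\mathsf M}
\newcommand{\sfJ}{\mathsf J}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\begin{document}

\title[Vortex loops bounding domain walls]{Dynamics of vortex loops bounding domain walls for the Rabi-coupled Gross--Pitaevskii system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Son and Stephanov predicted that in a two-component condensate with Rabi coupling, a vortex in one component is the edge of a domain wall, whose tension pulls on it. We derive the resulting motion law from the three-dimensional Gross--Pitaevskii system, in the regime where line and wall tensions are comparable. For all well-prepared data the wall remains a minimal surface, and its edge moves by binormal curvature plus a constant multiple of the normal to the wall. This holds as long as the limit is smooth, embedded and strictly stable. No symmetry is assumed.
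\end{abstract}

\maketitle

\section{Introduction}

When two internal states of a Bose--Einstein condensate are coupled by a resonant field, their phases tend to lock. A vortex in a single component frustrates this locking. Son and Stephanov \cite{SoSt} argued that the frustration is confined to a thin wall, across which the relative phase turns by $2\pi$, and that the vortex is the edge of this wall. They compared the wall to a soap film, and the force it exerts to the one that confines quarks.

In the plane, Tylutki, Pitaevskii, Recati and Stringari \cite{TPRS} balanced the wall tension against the Magnus force. They found that two vortices joined by a wall should rotate at a rate inversely proportional to their distance. In three dimensions the same balance suggests that the wall is at each instant a minimal surface $\Sigma_t$, whose edge in the $j$-th component has normal velocity
\begin{equation}\label{law}
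V=\tau\times\kappa+\sigma_j\frac{\beta}{m_j}\,n,\qquad \sigma_1=1,\quad\sigma_2=-1 .
\end{equation}
Here $\tau$ and $\kappa$ are the unit tangent and curvature vector of the edge, $n$ is the unit normal to $\Sigma_t$, $m_j$ is the line tension and $\beta$ is the wall tension. The law is nonlocal, since $n$ is found by solving a Plateau problem. It is the Hamiltonian flow of length plus spanned area for the symplectic form of Marsden and Weinstein \cite{MW}.

As far as we know, these laws have so far been supported only by formal arguments and simulations, even in the plane. Simulations also show that a moving wall may break by nucleating new vortices when the coupling is strong \cite{TPRS,GPSR,IK}, so a derivation has to exclude this.

\smallskip
The purpose of this paper is to prove \eqref{law} for the system
\begin{equation}\label{gp}
m_j\big(i\ell\,\partial_tu_j+\Delta u_j\big)=\frac1{\ep^2}\sum_{l=1}^2c_{jl}(|u_l|^2-1)u_j+k^2(u_j-u_{3-j}),\qquad j=1,2,
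\end{equation}
on a flat torus $\T=(\R/L_0\Z)^3$. This is the model of \cite{SoSt}, with each wave function divided by its ground state value. The symmetric matrix $(c_{jl})$ is positive definite, which means that the components are miscible. The constants $m_j>0$ are proportional to the background densities and are normalized by $m_1^{-1}+m_2^{-1}=1$. We fix $\beta>0$ and set
\[
\ell:=|\log\ep|,\qquad k:=\pi\beta\ell/8 .
\]
Vortex cores have width $\ep$ and energy $\pi m_j\ell$ per unit length. Walls have width $1/k$ and energy $8k=\pi\beta\ell$ per unit area. Thus both tensions are present in the limit $\ep\to0$.

\subsection{Statement of main result}

A \emph{film} is a smooth compact oriented embedded surface $\Sigma\subset\T$ whose boundary components are split into two families $\Gamma^1,\Gamma^2$, one of which may be empty. We orient $\Gamma^1$ like $\partial\Sigma$ and $\Gamma^2$ oppositely. We assume that $\Gamma^1$, and hence $\Gamma^2$, is null-homologous, as is any vorticity on a torus. We identify curves and surfaces with the vector measures $\tau\mathcal H^1$ and $n\mathcal H^2$. Then $\curl\Sigma=\Gamma^1-\Gamma^2$, and we set
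\[
\Gamma:=m_1\Gamma^1+m_2\Gamma^2,\qquad H(\Sigma):=m_1\mathcal H^1(\Gamma^1)+m_2\mathcal H^1(\Gamma^2)+\beta\mathcal H^2(\Sigma).
\]

A minimal film is \emph{strictly stable} if the first Dirichlet eigenvalue of $-\Delta_\Sigma-|\mathrm{II}|^2$ is positive, where $\mathrm{II}$ is the second fundamental form. In particular it has no closed component. A \emph{film flow} is a smooth isotopy $(\Sigma_t)_{0\le t\le T}$ of strictly stable minimal films whose edges $\Gamma^j_t$ move by \eqref{law}. If $\nu$ denotes the outer conormal, then \eqref{law} is equivalent to
\begin{equation}\label{law2}
m_jV\times\tau=m_j\kappa-\beta\nu .
\end{equation}
The right-hand side is minus the first variation of $H$. Hence $H(\Sigma_t)$ is constant, and we denote it by $H$.

For $u\in H^1(\T,\C^2)$, let $F(u)=\frac14\sum c_{jl}(|u_j|^2-1)(|u_l|^2-1)$ and
\[
\mu_\ep(u):=\frac1{\pi\ell}\Big(\sum_j\frac{m_j}2|\nabla u_j|^2+\frac{F(u)}{\ep^2}+\frac{k^2}2|u_1-u_2|^2\Big),\qquad E_\ep(u):=\int_\T\mu_\ep(u).
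\]
As for the scalar cubic equation \cite{Bo}, the system \eqref{gp} is globally well posed in $H^1$, its solutions are limits of smooth ones, and $E_\ep$ is conserved.

A dot between complex numbers is the real inner product. The vortices are located by the vorticities, and the wall by the counterflow:
\[
J(u_j):=\frac1{2\pi}\curl(iu_j\cdot\nabla u_j),\qquad S(u):=\frac1{2\pi}\big(iu_1\cdot\nabla u_1-iu_2\cdot\nabla u_2\big).
\]
Let $\|\cdot\|_*$ be the norm dual to $W^{1,\infty}(\T)$, and put
\[
d(u,\Sigma):=\|J(u_1)-\Gamma^1\|_*+\|J(u_2)-\Gamma^2\|_*+\|S(u)-\Sigma\|_* .
\]

\begin{theorem}\label{T1}
Let $(\Sigma_t)_{0\le t\le T}$ be a film flow. Let $u_\ep$ solve \eqref{gp} with initial data $u^0_\ep\in H^1(\T,\C^2)$ such that, as $\ep\to0$,
\begin{equation}\label{wp}
d(u_\ep^0,\Sigma_0)\to0,\qquad \limsup E_\ep(u_\ep^0)\le H(\Sigma_0).
\end{equation}
Then
\[
\sup_{0\le t\le T}d(u_\ep(t),\Sigma_t)\to0 ,
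\]
and $\mu_\ep(u_\ep(t))\rightharpoonup m_1|\Gamma_t^1|+m_2|\Gamma^2_t|+\beta|\Sigma_t|$ as measures for every $t\in[0,T]$.
\end{theorem}

The hypotheses can be met from any initial shape.

\begin{theorem}\label{T2}
Let $\Sigma_0$ be a strictly stable minimal film. Then there is a film flow starting from $\Sigma_0$ on some interval $[0,T]$ with $T>0$, and there are data satisfying \eqref{wp}.
\end{theorem}

\noindent{\bf Comments.}
The energy is prescribed only to leading order, and no profile is imposed on the cores or on the wall. The wall may have any topology and need not be area-minimizing. The conclusion shows in particular that it does not break.

A flat disc of radius $R$ bounded by $\Gamma^1$ translates with speed $1/R+\beta/m_1$. Data independent of $x_3$ give the planar problem, in which films are unions of disjoint segments. For a segment joining positive vortices $a_1,a_2$ in the two components, \eqref{law} gives
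\[
m_1\dot a_1=-m_2\dot a_2=-\beta\,\frac{(a_1-a_2)^\perp}{|a_1-a_2|}.
\]
The pair rotates against its own circulation, at the rate $\beta/|a_1-a_2|$. This is the wall term in formula (5) of \cite{TPRS}, which is thereby justified for a homogeneous condensate.

Earlier rigorous results on Gross--Pitaevskii vortex dynamics concern vortices without walls. The point vortex law is due to \cite{CJ,LX}. In three dimensions, Jerrard \cite{Je} treated a circular ring and obtained a conditional result for general curves. Jerrard and Smets \cite{JS21} treated nearly parallel filaments. Recently del Pino, Juneman, Musso and Wei \cite{DJMW} constructed, for each smooth embedded binormal flow, a family of solutions of the scalar equation that follows it. They describe these particular solutions much more precisely than we do, whereas Theorem \ref{T1} concerns every well-prepared family. For fractional vortices joined by walls, the results known to us are static and two-dimensional \cite{BCDP,GMM,CMSW}.

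We do not obtain a rate. We also do not treat trapping potentials, the regime $k\gg\ell$, or the evolution after a loss of stability or embeddedness.

\medskip
The proof is a Gr\"onwall argument for an energy excess $D$. As in \cite{JS21}, we bound $D$ by a linear functional of the vorticity plus a squared distance, and we use test fields that are isotropic at the cores. The excess is built from approximate calibrations, as in \cite{JS15} for curves and \cite{FLS} for diffuse interfaces.

The obstacle is that the stress can differ from its ideal value by $\sqrt D$ in two ways: a core can be elliptical, and a wall can be too thick or too thin. An isotropic test field does not see the first effect. It cannot also be blind to the second, because the area of $\Sigma_t$ is not constant. We control the thickness instead by a virial identity for the relative phase. This costs a logarithm, which can be absorbed as in Yudovich's uniqueness proof \cite{Yu}.

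The rest of this introduction states the intermediate results and deduces Theorem \ref{T1}. They are proved in Sections \ref{S:dyn}--\ref{S:time}. Section \ref{S:ex} contains the proof of Theorem \ref{T2}.

\subsection{Further notation}

Fix the film flow. Constants $c,C$ may depend on it, but not on $t$ or $\ep$. We write $\la\cdot,\cdot\ra$ for the pairing of fields with measures. A film is \emph{critical} for a functional if the functional is stationary under all smooth deformations of $\T$, including those that move the edge.

Extend $\Sigma_t$ slightly beyond its boundary, smoothly in $t$. Let $\rho$ be a smooth function on the extension that is negative exactly in the interior of $\Sigma_t$ and equals the signed geodesic distance near $\partial\Sigma_t$. Nearby points are written $x=x'+z\,n(x')$ with $x'$ on the extension. Functions of $x'$ are regarded as functions of $x$. For a small fixed $r$, set
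\[
N_r:=\{\rho<r,\ |z|<r\},\qquad \omega:=z^2+\rho_+\ \text{ in }N_r,\qquad\omega:=1\ \text{ elsewhere}.
\]
Note that $\dist(\cdot,\Sigma_t)^2\le C\omega$. We call a field $A$ of symmetric matrices \emph{isotropic} if, at each point of $\partial\Sigma_t$, its restriction as a quadratic form to $\tau^\perp$ is a multiple of the identity.

The stress of $u$ is the matrix
\[
M_\ep(u):=\frac1{\pi\ell}\sum_jm_j\big(\partial_au_j\cdot\partial_bu_j\big)_{a,b=1}^3 .
\]
On the set $\mathcal G=\{||u_j|-1|\le\sqrt\ep,\ j=1,2\}$ we write $u_j=|u_j|e^{i\theta_j}$ and $\phi=\theta_1-\theta_2$. Let $w(\phi):=|1-e^{i\phi}|$, so that $\int_0^{2\pi}w=8$. For periodic $h$ put $\av(h):=\frac18\int_0^{2\pi}hw$. Define
\[
q:=\frac{1_{\mathcal G}\nabla\phi}{\sqrt{\pi\ell}},\qquad b:=\frac{1_{\mathcal G}\,k\,w(\phi)}{\sqrt{\pi\ell}},
\]
and define the remaining energy $R_\ep\ge0$ by
\[
\pi\ell R_\ep:=\frac{F(u)}{\ep^2}+1_{\mathcal G^c}\sum_j\frac{m_j}2|\nabla u_j|^2+1_{\mathcal G}\Big(\sum_j\frac{m_j}2\big|\nabla|u_j|\big|^2+\frac{|m_1\nabla\theta_1+m_2\nabla\theta_2|^2}{2(m_1+m_2)}\Big).
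\]

Finally, let $\varpi(x):=\inf_{0<\delta\le1/e}(x|\log\delta|+\delta)$ for $x\ge0$. This function is concave and increasing, satisfies $\varpi(x)\ge x$, and equals $x(1+|\log x|)$ for $x\le1/e$.

\subsection{Variational aspects of walls bounded by vortices}

\begin{lemma}\label{L:dec}
The following hold uniformly over maps with $E_\ep(u)\le C_0$, where $o(1)$ denotes a term tending to zero in $L^1(\T)$. First,
\[
\mu_\ep=\tfrac12|q|^2+\tfrac12b^2+R_\ep+o(1),\qquad |M_\ep-q\otimes q|\le CR_\ep+o(1).
\]
Second, for each continuous $2\pi$-periodic function $h$,
\begin{equation}\label{avg}
h(\phi)\,b\,q=\beta\av(h)\,S(u)+\nabla o(1)+o(1).
\end{equation}
\end{lemma}

A \emph{configuration} is a triple $(J^1,J^2,S)$ of two integral $1$-cycles and an integral $2$-current with $\curl S=J^1-J^2$. We write $J=m_1J^1+m_2J^2$.

\begin{proposition}\label{P:comp}
Suppose that $E_\ep(u_\ep)\le C_0$. Along a subsequence, the triple $(J(u_{\ep,1}),J(u_{\ep,2}),S(u_\ep))$ converges in $\|\cdot\|_*$ to a configuration, and
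\[
\mu_\ep(u_\ep)\rightharpoonup\mu\ge m_1|J^1|+m_2|J^2|+\beta|S|.
\]
\end{proposition}

We compare configurations with $\Sigma_t$ by means of the following fields.

\begin{lemma}\label{L:fields}
There are smooth fields $X^1,X^2,\bar n,Z$ on $\T\times[0,T]$, and a continuous field $\xi$ that is uniformly Lipschitz in $x$, with these properties.
\begin{enumerate}
\item[(a)] $X^1$ and $X^2$ have disjoint supports. Moreover $X^j=\tau$ on $\Gamma^j_t$ and $|X^j|\le1-c\dist(\cdot,\Gamma^j_t)^2$. (If $\Gamma^j$ is empty, $X^j=0$ and the distance is read as $1$.)
\item[(b)] $|\bar n|\le1$, and $\bar n=n(x')$ in $N_r$. Moreover $\xi=n$ on $\Sigma_t$, $|\xi|\le1-c\omega$, and $\xi=\curl Y$ in $N_{r/2}$ for a field $Y$ bounded in $C^{1,1}(\T)$.
\item[(c)] The flow of $U:=\curl Z$ transports $\Sigma_t$, and the symmetric part of $\nabla U$ is isotropic.
\end{enumerate}
\end{lemma}

Let $X=X^1+X^2$. The \emph{excess} of a configuration at time $t$ is
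\begin{equation}\label{D}
D:=H-\la X,J\ra-\beta\la\xi,S\ra .
\end{equation}
We call the configuration \emph{admissible at time $t$} if
\begin{gather*}
m_1|J^1|(\T)+m_2|J^2|(\T)+\beta|S|(\T)\le H,\\
\|J^1-\Gamma^1_t\|_*+\|J^2-\Gamma^2_t\|_*+\|S-\Sigma_t\|_*\le\delta_0 .
\end{gather*}

\begin{proposition}\label{P:stat}
There exist $\delta_0,K,C>0$ such that every configuration admissible at time $t$ has $D\ge0$ and satisfies the following, for all smooth fields $\alpha,\zeta$.
\begin{enumerate}
\item[(i)] $|\la\alpha,J^j-\Gamma^j_t\ra|\le C\|\alpha\|_{C^1}\sqrt D$ and $|\la\zeta,S-\Sigma_t\ra|\le C\|\zeta\|_{C^3}\sqrt D$.
\item[(ii)] If $\Sigma_t$ is critical for $\Sigma\mapsto\la\alpha,\Gamma\ra+\la\zeta,\Sigma\ra$, then
\[
|\la\alpha,J-\Gamma_t\ra+\la\zeta,S-\Sigma_t\ra|\le C(\|\alpha\|_{C^2}+\|\zeta\|_{C^3})D .
\]
\item[(iii)] $D\le-2\la Z,J-\Gamma_t\ra+K\|J-\Gamma_t\|^2_{H^{-7}}$.
\end{enumerate}
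\end{proposition}

The right-hand side of (iii) involves only the total vorticity $J$. This matters because the two components exchange momentum, and only their total momentum obeys a conservation law.

\subsection{Compactness in time}

Let $u_\ep$ be as in Theorem \ref{T1}. By Proposition \ref{P:comp} and \eqref{wp}, $E_\ep(u_\ep)\to H$. Put $J_\ep=\sum m_jJ(u_{\ep,j})$. For small $\ep$, let $T_\ep$ be the largest time in $[0,T]$ such that the continuous function $d(u_\ep(t),\Sigma_t)$ is at most $\delta_0$ on $[0,T_\ep]$.

\begin{proposition}\label{P:time}
Every sequence $\ep\to0$ has a subsequence along which $T_\ep\to T_*$, $J_\ep(t)\to J_t$ in $C([0,T];H^{-7})$, and
\[
\mu_\ep\rightharpoonup\mu_t\,dt,\qquad M_\ep\rightharpoonup M_t\,dt,\qquad b\,q\rightharpoonup\beta S_t\,dt
\]
as measures on $\T\times(0,T)$. The map $t\mapsto J_t$ is Lipschitz in $H^{-7}$. For almost every $t<T_*$:
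\begin{enumerate}
\item[(a)] $\mu_t(\T)=H$, the measures $J_t$ and $S_t$ are mutually singular, $M_t\ge0$, $\frac12\tr M_t\le\mu_t$, $\beta|S_t|\le\mu_t$, and
\begin{equation}\label{prod}
M_t(e,e)+M_t(e',e')\ge2(e\times e')\cdot J_t\qquad\text{for all }e,e'\in\R^3 .
\end{equation}
\item[(b)] Let $D(t)$ be given by \eqref{D} with $J_t,S_t$. Then $D(t)\ge0$, and (i)--(iii) of Proposition \ref{P:stat} hold for $J_t,S_t$. In (i), $J^j-\Gamma^j_t$ is replaced by $J_t-\Gamma_t$. In (ii), $\alpha,\zeta$ form any given smooth time-dependent family satisfying the hypothesis.
\end{enumerate}
\end{proposition}

\subsection{Proof of the main theorem}

For $t\in[0,T_*]$ define
\[
I_1(t):=\|J_t-\Gamma_t\|_{H^{-7}}^2,\qquad I_2(t):=-\la Z,J_t-\Gamma_t\ra .
\]
These functions are Lipschitz and vanish at $t=0$. The next lemma is proved in Section \ref{S:dyn}.

\begin{lemma}\label{L:gron}
For almost every $t<T_*$, we have $|I_1'|\le CD$ and $|I_2'|\le C\varpi(D)$.
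\end{lemma}

\begin{proof}[Proof of Theorem \ref{T1}]
Work along a subsequence given by Proposition \ref{P:time}, and let $I=2I_2+KI_1$. By (iii), $0\le D\le I$ almost everywhere, so $I'\le C\varpi(I)$. Since $I(0)=0$ and $\int_0^1dx/\varpi(x)=\infty$, Osgood's lemma gives $I=0$. Thus $D=0$, and (i) gives $J_t=\Gamma_t$ for all $t\in[0,T_*]$.

Now take any times $t_\ep\le T_\ep$ with $t_\ep\to t$. By Proposition \ref{P:comp}, the vorticities and counterflow of $u_\ep(t_\ep)$ converge along a subsequence to a configuration admissible at time $t$. Its total vorticity is $J_t=\Gamma_t$. By (iii) its excess is zero, and by (i) it equals $(\Gamma^1_t,\Gamma^2_t,\Sigma_t)$. Hence $\sup_{t\le T_\ep}d(u_\ep(t),\Sigma_t)\to0$, and so $T_\ep=T$ for small $\ep$.

Since the initial sequence was arbitrary, the first conclusion follows. The second follows from the lower bound in Proposition \ref{P:comp}, in which both sides have mass $H$.
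\end{proof}

\section{Dynamics}\label{S:dyn}

Multiplying \eqref{gp} by $\nabla u_j$ and summing, we find that
\[
\ell\,\partial_t\sum_jm_j\,iu_j\cdot\nabla u_j+2\pi\ell\dv M_\ep
\]
is a gradient. Let $Z'$ be any smooth field, and let $A$ be the symmetric part of $\nabla\curl Z'$, which is traceless. Then
\begin{equation}\label{mom}
\frac d{dt}\la Z',J_\ep\ra=\la\partial_tZ',J_\ep\ra+\la A,M_\ep\ra .
\end{equation}
The same identity holds for the limits $J_t,M_t$.

For traceless symmetric $A$, define
\[
\alpha_A:=A(X,X)X-2AX,\qquad\zeta_A:=2A\bar n-A(\bar n,\bar n)\bar n .
\]
For unit vectors $\theta$ we have the identities
\begin{equation}\label{lin}
\begin{aligned}
\alpha_A\cdot\theta+A(\theta,\theta)&=A(\theta-X,\theta-X)-A(X,X)(1-X\cdot\theta),\\
A(\theta,\theta)-\zeta_A\cdot\theta&=A(\theta-\bar n,\theta-\bar n)-A(\bar n,\bar n)(1-\bar n\cdot\theta).
\end{aligned}
\end{equation}
The first variation of $H$ at any film, in the direction $\curl Z'$, is
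\begin{equation}\label{dH}
\delta H[\curl Z']=\sum_jm_j\int_{\Gamma^j}A(\tau,\tau)-\beta\int_\Sigma A(n,n).
\end{equation}
The variation of $\la Z',\Gamma^j\ra$ in a direction $h$ is $\int_{\Gamma^j}\curl Z'\cdot(h\times\tau)$. So \eqref{law2} and \eqref{dH} give the counterpart of \eqref{mom},
\begin{equation}\label{mom0}
\frac d{dt}\la Z',\Gamma_t\ra=\la\partial_tZ'+\alpha_A,\Gamma_t\ra+\beta\la\zeta_A,\Sigma_t\ra .
\end{equation}

To compare \eqref{mom} with \eqref{mom0} we must identify the stress. We begin with the virial identity.

\begin{lemma}\label{L:vir}
For $0<\delta\le1/e$ there is a smooth $2\pi$-periodic function $g_\delta$, with $g_\delta(0)=0$ and $|g_\delta'|\le C|\log\delta|$, such that $\chi_\delta:=g_\delta'-g_\delta w'/w$ satisfies
\begin{equation}\label{chi}
|\chi_\delta-1|\le Ch_\delta,\qquad h_\delta:=\frac{\delta^2}{\delta^2+w^2}.
\end{equation}
Moreover, for every $a\in C_c^\infty(\T\times(0,T))$ and as $\ep\to0$,
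\begin{equation}\label{vir}
\Big|\iint a\,\big[g_\delta'(\phi)(|q|^2+b^2)-\chi_\delta(\phi)b^2\big]\Big|\le C|\log\delta|\iint|a|R_\ep+o(1).
\end{equation}
The constant $C$ is independent of $\delta$ and $a$.
\end{lemma}

\begin{proof}
{\bf 1.} Let $g=w\log\tan(\phi/4)$ on $(0,2\pi)$, extended periodically. Then $w(g/w)'=1$. For $\phi$ near $0$, of either sign,
\[
g(\phi)=\sin(\phi/2)\log w^2-2\sin(\phi/2)\log\big(4\cos^2(\phi/4)\big).
\]
Hence $g=g_0\log w^2+g_1$, where $g_0,g_1$ are smooth and periodic, $g_0=\sin(\phi/2)$ near $0$, and $g_1(0)=0$. Set $g_\delta=g_0\log(\delta^2+w^2)+g_1$. Then
\[
\chi_\delta=w(g_\delta/w)'=1+w\,(g_0/w)'\log\Big(1+\frac{\delta^2}{w^2}\Big)-2w'\,\frac{g_0}w\,h_\delta .
\]
Since $g_0/w=\pm\frac12$ near $0$, this proves \eqref{chi}.

{\bf 2.} Write $p_j=|u_j|^2$ and $p=p_1-p_2$. Let $\chi_0(p_1,p_2)$ be a cutoff supported in $(\frac12,2)^2$ and equal to $1$ near $(1,1)$. Define $G\in C_c^\infty(\C^2)$ by
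\[
G=\tfrac12\chi_0\,p\,\big[g_0(\phi)\log(\delta^2+w(\phi)^2+p^2)+g_1(\phi)\big].
\]
The product $p\,g_0(\phi)$ vanishes to second order at $(p,\phi)=(0,0)$. Therefore $\|G\|_{C^2}\le C|\log\delta|$, which includes the bound on $g_\delta'$.

Let $v_j=m_j^{-1}i\nabla_{u_j}G$. In the coordinates $(p_j,\theta_j)$, the flow of the vector field $v$ on $\C^2$ is
\[
\dot\theta_j=\frac2{m_j}\partial_{p_j}G,\qquad\dot p_j=-\frac2{m_j}\partial_{\theta_j}G .
\]
In particular $|\dot p_j|\le C|\log\delta|\,|p|$. On $\mathcal T=\{p_1=p_2=1\}$ we have $\dot\theta_j=\sigma_jg_\delta/m_j$, and so $\dot\phi=g_\delta$.

With $W=\ep^{-2}F+\frac{k^2}2|u_1-u_2|^2$, equation \eqref{gp} gives
\begin{multline}\label{vir0}
\iint a\Big[\sum_jm_j\nabla u_j\cdot\nabla\big(v_j(u)\big)+\nabla W(u)\cdot v(u)\Big]\\
=-\ell\iint\partial_ta\;G(u)-\iint\nabla a\cdot\sum_jm_j\nabla u_j\cdot v_j(u).
\end{multline}
We have $|G|\le C_\delta\sqrt F$ and $\|\nabla u\|_{L^2}\le C\sqrt\ell$. Thus the right-hand side is $o(\ell)$.

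{\bf 3.} The first term in the bracket is a quadratic form in $\nabla u$. Its coefficients are bounded by $C|\log\delta|$ and are $C_\delta$-Lipschitz in $u$. On $\mathcal G^c$ it is therefore at most $C|\log\delta|\,\ell R_\ep$. On $\mathcal G$ we may evaluate the coefficients at the nearest point of $\mathcal T$, with an error $C_\delta\sqrt\ep|\nabla u|^2$.

This form is the derivative of $\frac12\sum m_j\big(|\nabla p_j|^2/(4p_j)+p_j|\nabla\theta_j|^2\big)$ along the flow of $v$. On $\mathcal T$ it equals
\[
\sum_jm_j\big(\tfrac14\nabla p_j\cdot\nabla\dot p_j+\nabla\theta_j\cdot\nabla\dot\theta_j\big).
\]
Near $\mathcal T$, the function $G$ depends only on $(p,\phi)$ and is odd in $p$. Hence $\partial_p^2G=\partial_\phi^2G=0$ on $\mathcal T$, and no mixed term $\nabla p\cdot\nabla\theta$ occurs. The form is thus
\[
g_\delta'(\phi)|\nabla\phi|^2+O\Big(|\log\delta|\sum_j|\nabla p_j|^2\Big).
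\]

Next, the bound on $\dot p_j$ gives $|\nabla F\cdot v|\le C|\log\delta|F$. The Rabi term contributes $1_{\mathcal G}k^2ww'g_\delta=\pi\ell(g_\delta'-\chi_\delta)b^2$. The error here is at most $C_\delta k^2(\sqrt\ep+|\mathcal G^c|)$ in $L^1$, and $|\mathcal G^c|\le C\ep\ell$ by the energy bound. Dividing \eqref{vir0} by $\pi\ell$ gives \eqref{vir}.
\end{proof}

\begin{proposition}\label{P:stress}
For almost every $t<T_*$ and every smooth traceless symmetric field $A$, the quantity
\[
\mathcal E(A):=\la A,M_t\ra-\la\alpha_A,J_t\ra-\beta\la\zeta_A,S_t\ra
\]
satisfies $|\mathcal E(A)|\le C\|A\|_{C^0}\sqrt{D(t)}$. If $A$ is isotropic, then $|\mathcal E(A)|\le C\|A\|_{C^1}\varpi(D(t))$.
\end{proposition}

\begin{proof}
By \eqref{prod}, $|J_t|\le\frac12\tr M_t\le\mu_t$. Since $J_t$ and $S_t$ are mutually singular,
\[
\mu_t-X\cdot J_t-\beta\xi\cdot S_t=\sfd\,\mu_t,\qquad0\le\sfd\le2,\qquad\int\sfd\,d\mu_t=D(t).
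\]
Choose a Borel set $\mathcal N$ that carries $J_t$ and is null for $S_t$. We estimate the density of $A:M_t-\alpha_A\cdot J_t-\beta\zeta_A\cdot S_t$ with respect to $\mu_t$, first on $\mathcal N$ and then on its complement.

{\bf 1.} \emph{The vortices.} On $\mathcal N$, let $\sfM,\sfJ$ be the densities of $M_t,J_t$, so that $\sfd=1-X\cdot\sfJ$. If $\sfJ=0$, then $\sfd=1$ and the bounds below are trivial. Otherwise let $\theta=\sfJ/|\sfJ|$. From $|\sfJ|\le1$ and Lemma \ref{L:fields}(a),
\[
(1-|\sfJ|)+(1-X\cdot\theta)+|\theta-X|^2+\dist(\cdot,\partial\Sigma_t)^2\le C\sfd .
\]

Take an oriented orthonormal basis with $e_3=\theta$ and $\sfM_{12}=0$. We use $\tr\sfM\le2$ and $|\sfJ|\ge1-\sfd$, and apply \eqref{prod} to three kinds of pairs.
\begin{itemize}
\item The pair $(e_1,e_2)$ gives $\sfM_{11}+\sfM_{22}\ge2-2\sfd$. Hence $0\le\sfM_{33}\le2\sfd$.
\item The pairs $(e_1\pm e_3,e_2)$ and $(e_1,e_2\pm e_3)$ give $|\sfM_{13}|,|\sfM_{23}|\le\sfd$.
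\item The pairs $(\lambda e_1,e_2/\lambda)$ give $\sfM_{11}\sfM_{22}\ge|\sfJ|^2$. Hence $(\sfM_{11}-\sfM_{22})^2\le8\sfd$.
\end{itemize}
As $A$ is traceless, these bounds and \eqref{lin} yield
\[
|A:\sfM-\alpha_A\cdot\sfJ|\le C|A|\,\sfd+C|A_{11}-A_{22}|\sqrt\sfd .
\]
If $A$ is isotropic, comparison with the nearest point of $\partial\Sigma_t$ shows that
\[
|A_{11}-A_{22}|\le C\|A\|_{C^1}\big(\dist(\cdot,\partial\Sigma_t)+|\theta-X|\big)\le C\|A\|_{C^1}\sqrt\sfd .
\]

{\bf 2.} \emph{The wall.} Consider the nonnegative function
\[
d_\ep:=\tfrac12|q-b\xi|^2+\tfrac12(1-|\xi|^2)b^2+R_\ep .
\]
By Lemma \ref{L:dec}, $d_\ep\rightharpoonup\tilde d_t\,dt$, where $\tilde d_t=\mu_t-\beta\xi\cdot S_t$. Off $\mathcal N$ we have $\tilde d_t=\sfd\mu_t$. Lemma \ref{L:fields}(b) gives $|\xi-\bar n|^2+1-|\bar n|^2\le C(1-|\xi|)$. Therefore
\begin{equation}\label{eq1}
|q|^2+b^2-2b\,\bar n\cdot q=|q-b\bar n|^2+(1-|\bar n|^2)b^2\le Cd_\ep .
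\end{equation}

Passing to a further subsequence, let $b^2\rightharpoonup P_t\,dt$. Expanding $q=b\bar n+(q-b\bar n)$ in $q\otimes q$, we obtain
\begin{equation}\label{eq2}
\big|A:M_t-2\beta A\bar n\cdot S_t+A(\bar n,\bar n)P_t\big|\le C|A|\,\tilde d_t .
\end{equation}
It remains to find $P_t$. By \eqref{eq1}, we may replace $|q|^2+b^2$ by $2b\,\bar n\cdot q$ in \eqref{vir}, provided $R_\ep$ is replaced by $d_\ep$. Integration by parts on $(0,2\pi)$ gives $2\av(g'_\delta)=\av(\chi_\delta)$. So by \eqref{avg},
\[
\limsup_{\ep\to0}\Big|\iint a\,\chi_\delta(\phi)b^2-\beta\av(\chi_\delta)\int\la a\bar n,S_t\ra\,dt\Big|\le C|\log\delta|\int\la|a|,\tilde d_t\ra\,dt .
\]

To replace $\chi_\delta$ by $1$ we use \eqref{chi}. We have $\av(h_\delta)\le C\delta$, and \eqref{eq1} gives
\[
h_\delta b^2\le2h_\delta\,b\,\bar n\cdot q+Cd_\ep .
\]
By \eqref{avg}, the first term on the right tends to $2\beta\av(h_\delta)\bar n\cdot S_t\,dt$, which is at most $C\delta\mu_t\,dt$. Hence, for almost every $t$ and all rational $\delta\in(0,1/e]$,
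\[
|P_t-\beta\bar n\cdot S_t|\le C\big(|\log\delta|\,\tilde d_t+\delta\mu_t\big).
\]
Insert this in \eqref{eq2}, restrict to the complement of $\mathcal N$, and optimize $\delta$ pointwise. On that set,
\[
|A:M_t-\beta\zeta_A\cdot S_t|\le C|A|\,\varpi(\sfd)\,\mu_t .
\]

{\bf 3.} We have $\sfd\le\varpi(\sfd)\le C\sqrt\sfd$. Both claims now follow by integration and Jensen's inequality.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L:gron}]
Subtracting \eqref{mom0} from the limit of \eqref{mom} gives
\begin{equation}\label{diff}
\frac d{dt}\la Z',J_t-\Gamma_t\ra=\la\partial_tZ'+\alpha_A,J_t-\Gamma_t\ra+\beta\la\zeta_A,S_t-\Sigma_t\ra+\mathcal E(A).
\end{equation}
First let $Z'$ be independent of time. By (i) and Proposition \ref{P:stress}, the right-hand side is at most $C\|Z'\|_{C^5}\sqrt D$. Since $H^7\subset C^5$, we get $\|\partial_t(J_t-\Gamma_t)\|_{H^{-7}}\le C\sqrt D$. Also $I_1\le CD$ by (i). Hence $|I_1'|\le CD$.

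Now take $Z'=Z$. Then $A$ is isotropic, so $|\mathcal E(A)|\le C\varpi(D)$. By (ii), it suffices to show that $\Sigma_t$ is critical for
\begin{equation}\label{crit}
\Sigma\mapsto\la\partial_tZ+\alpha_A,\Gamma\ra+\beta\la\zeta_A,\Sigma\ra .
\end{equation}

On $\Gamma_t^j$, the field $U-V$ is tangent to the curve. So \eqref{law2} says that $\Sigma_t$ is critical for $\mathcal F_t(\Sigma):=H(\Sigma)-\la Z(t),\Gamma\ra$. Let $\Phi_{t'}$ be the flow of $U$ from time $t$ to time $t'$. Since $\Phi_{t'}\Sigma_t=\Sigma_{t'}$, the film $\Sigma_t$ is critical for $\Sigma\mapsto\mathcal F_{t'}(\Phi_{t'}\Sigma)$ for every $t'$. It is therefore critical for the derivative of this functional at $t'=t$. Because $\curl Z\cdot(U\times\tau)=0$, that derivative is
\[
\Sigma\mapsto\delta H[U]-\la\partial_tZ,\Gamma\ra .
\]

By \eqref{dH}, the sum of this functional and \eqref{crit} is an integral of the right-hand sides of \eqref{lin}, with $\theta=\tau$ on the edges and $\theta=n$ on the surface. For a deformation of $\Sigma_t$ of size $\lambda$, these terms are $O(\lambda^2)$. Thus $\Sigma_t$ is critical for \eqref{crit}.
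\end{proof}

\section{Proofs of variational results}\label{S:var}

\subsection{Tools}

We use the following facts about scalar maps $v_\ep\in H^1(\T,\C)$ with $\int|\nabla v_\ep|^2+\ep^{-2}(1-|v_\ep|^2)^2\le C\ell$.

By \cite{JSo,ABO}, a subsequence of $J(v_\ep)$ converges in $\|\cdot\|_*$ to an integral cycle $J$. The convergence is flat: in any small ball, $J(v_\ep)-J$ is the curl of a measure whose mass tends to zero. By the product estimate of Sandier and Serfaty \cite{SaSe}, for continuous $f\ge0$ and $e,e'\in\R^3$,
\begin{equation}\label{SS}
\liminf_{\ep\to0}\frac1{\pi\ell}\int f\big(|e\cdot\nabla v_\ep|^2+|e'\cdot\nabla v_\ep|^2\big)\ge2\int f\,(e\times e')\cdot dJ .
\end{equation}
These results apply to each component of a map with bounded $E_\ep$, since $(c_{jl})$ is positive definite.

\begin{proof}[Proof of Lemma \ref{L:dec}]
The energy bound gives $\int(|u_j|^2-1)^2\le C\ep^2\ell$. Hence $\int_{\mathcal G^c}(1+|u|^4)\le C\ep\ell$, and the Rabi energy on $\mathcal G^c$ is negligible. On $\mathcal G$, replacing the factors $|u_j|$ by $1$ costs $o(1)$. Since $m_1m_2=m_1+m_2$,
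\[
\sum_jm_j\nabla\theta_j\otimes\nabla\theta_j=\nabla\phi\otimes\nabla\phi+\frac{(m_1\nabla\theta_1+m_2\nabla\theta_2)^{\otimes2}}{m_1+m_2}.
\]
This proves the first two statements.

In the same way, $2\pi S(u)=1_{\mathcal G}\nabla\phi+o(1)$. By definition, $bq=\frac\beta81_{\mathcal G}w\nabla\phi$. The function $\frac18hw-\frac1{2\pi}\av(h)$ has mean zero, so it has a periodic primitive $Q$ with $Q(0)=0$. With $\chi_0$ as in the proof of Lemma \ref{L:vir}, set $f=\chi_0Q(\phi)$. Then
\[
\nabla f=1_{\mathcal G}Q'(\phi)\nabla\phi+O(1_{\mathcal G^c}|\nabla u|),\qquad|f|\le C|u_1-u_2| .
\]
The error term tends to zero in $L^1$. So does $f$, because $\int|u_1-u_2|^2\le C/\ell$. This proves \eqref{avg}.
\end{proof}

Let $\mathcal V(x',z)$ be the Jacobian of the normal coordinates. Thus $\mathcal V(x',0)=1$ and $\dv(fn)=\mathcal V^{-1}\partial_z(\mathcal Vf)$.

\begin{lemma}\label{L:ext}
For each smooth field $\zeta$ there is a smooth field $Y[\zeta]$ on $\T$, depending linearly on $\zeta$ and smoothly on $t$, such that $\|Y[\zeta]\|_{C^2}\le C\|\zeta\|_{C^3}$ and
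\[
\curl Y[\zeta]=\zeta-\frac1{\mathcal V}\Big(\int_0^z\mathcal V\dv\zeta\,dz'\Big)n\qquad\text{in }N_r .
\]
\end{lemma}

\begin{proof}
The right-hand side is divergence free in $N_{2r}$, so it defines a closed $2$-form. Integrating along normals, we write this form as an exact form plus the pullback of its restriction $f\,d\mathcal H^2$ to the surface $\{z=0,\ \rho\le2r\}$. Every component of that surface has a boundary. We may therefore solve $\Delta\psi=f$ with zero boundary values, and then $f\,d\mathcal H^2=d*d\psi$. Cut off the resulting primitive outside $N_r$. The bound follows from Schauder estimates.
\end{proof}

\subsection{Proof of Proposition \ref{P:comp}}

The facts quoted above give limits $J^1,J^2$. Taking $e,e'$ orthonormal in \eqref{SS}, we get $\mu\ge m_1|J^1|+m_2|J^2|$. By \eqref{avg} with $h=1$, and since $|bq|\le\frac12(|q|^2+b^2)$, a subsequence of $S_\ep:=S(u_\ep)$ converges in $\|\cdot\|_*$ to a measure $S$ with $\beta|S|\le\mu$. Clearly $\curl S=J^1-J^2$.

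Thus $S$ is a normal $2$-current, and so it vanishes on $\mathcal H^2$-null sets \cite[4.1.21]{Fe}. In particular it is singular to $J^1$ and $J^2$, and the two lower bounds add.

It remains to prove that $S$ is integer rectifiable. In a small ball $B$, write $J^1-J^2=\curl S'$ with $S'$ integer rectifiable and of finite mass. By flat convergence,
\[
S_\ep=S'+\eta_\ep+\nabla f_\ep\quad\text{in }B,\qquad|\eta_\ep|(B)\to0,
\]
for some $f_\ep\in BV(B)$ of mean zero. By \eqref{avg}, $f_\ep$ differs from a bounded sequence in $BV$ by $o(1)$ in $L^1$. So $f_\ep\to f$ in $L^1$ along a subsequence, and $S=S'+\nabla f$.

Fix $h\in\R^3$. For a vector measure $\eta$, let $\eta^h=\int_0^1h\cdot\eta(\cdot+\lambda h)\,d\lambda$ be its integral along the segments $[x,x+h]\subset B$. Then
\[
S^h_\ep=(S')^h+\eta_\ep^h+f_\ep(\cdot+h)-f_\ep .
\]
The function $(S')^h$ counts signed crossings, so it is integer valued. Also $\eta_\ep^h\to0$ in $L^1$.

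For $x$ outside a set of measure $O(1/\ell)$, the integral of $|\nabla u_\ep|^2+\ep^{-2}F(u_\ep)$ over the segment is at most $\ell^2$. On such a segment $(|u_j|-1)^2\le C\ep\ell^2$, and therefore
\[
2\pi S_\ep^h(x)=\phi(x+h)-\phi(x)+O(\sqrt\ep\,\ell^2)\pmod{2\pi}.
\]
Since $u_1\bar u_2\to1$ in measure, it follows that $\dist(S^h_\ep,\Z)\to0$ in measure. Hence $f(x+h)-f(x)\in\Z$ for every $h$ and almost every $x$. So $f$ is integer valued up to a constant, and $S$ is integer rectifiable. \qed

\subsection{Proof of Lemma \ref{L:fields}}

For $X^j$, extend $\tau$ from $\Gamma^j_t$ by nearest-point projection. Multiply it by $1-\dist(\cdot,\Gamma^j_t)^2$ and by a cutoff supported in a thin tube. For $\bar n$, cut off $n(x')$.

\emph{Construction of $\xi$.} As in the classical theory of fields of extremals, we use a positive supersolution of the Jacobi equation. Let $\lambda>0$ lie below the first stability eigenvalue of every $\Sigma_t$. Solve
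\[
\Delta_\Sigma\varphi+(|\mathrm{II}|^2+\lambda)\varphi=0\ \text{ in }\Sigma_t,\qquad\varphi=1\ \text{ on }\partial\Sigma_t .
\]
Then $\varphi\ge1$ by the maximum principle. The field $\mathbf b=\nabla_\Sigma\log\varphi$ satisfies $\dv_\Sigma\mathbf b=-|\mathbf b|^2-|\mathrm{II}|^2-\lambda$. Extend it smoothly as a tangent field, and set
\[
\zeta=\big(1-\tfrac12(\lambda+|\mathbf b|^2)z^2\big)n-z\mathbf b .
\]
Then $|\zeta|^2=1-\lambda z^2+O(z^4)$. Where $\rho\le0$, minimality gives $\dv n=-z|\mathrm{II}|^2+O(z^2)$, and so $\dv\zeta=O(z^2)$. By smoothness, $\dv\zeta=O(z^2+\rho_+)$ throughout $N_r$. Hence
\[
\xi_0:=\curl Y[\zeta]-\frac{\rho_+}{\mathcal V}\,n=\zeta-\rho_+n+O(|z|^3+|z|\rho_+).
\]
After decreasing $r$, we obtain $|\xi_0|\le1-c\omega$ in $N_r$.

The field $\rho_+n/\mathcal V$ corresponds to the pullback of the form $\rho_+\,d\mathcal H^2$. Integration in $\rho$ from $0$ gives this form a $C^{1,1}$ primitive. So we may take $\xi=\chi\xi_0$, where $0\le\chi\le1$ is supported in $N_r$ and equals $1$ in $N_{r/2}$.

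\emph{Construction of $Z$.} Let $U_0$ be a smooth field generating the isotopy. Near $\partial\Sigma_t$, extend $\nu$ as the tangential gradient of $\rho$. Put
\[
U_1=U_0+a_1\rho\,\nu+a_2z\,\nu+a_3z\,n,
\]
with smooth $a_i$ supported near $\partial\Sigma_t$. The added terms are tangent to $\Sigma_t$ and vanish on its boundary, so $U_1$ still transports $\Sigma_t$. On $\partial\Sigma_t$ they add $a_1\nu\otimes\nu+a_2\nu\otimes n+a_3n\otimes n$ to the gradient. We can therefore arrange that the symmetric gradient $A$ of $U_1$ satisfies
\[
A(\nu,n)=0,\qquad A(\nu,\nu)=A(n,n)=-\tfrac12A(\tau,\tau)\qquad\text{on }\partial\Sigma_t .
\]
In particular $\dv U_1=0$ there. Set $Z=Y[U_1]$. The field $\curl Z-U_1$ vanishes on $\Sigma_t$, and its gradient vanishes on $\partial\Sigma_t$. This proves (c). \qed

\subsection{Proof of Proposition \ref{P:stat}}

We omit $t$, and we first work with
\[
D':=H-\sum_jm_j\la X^j,J^j\ra-\beta\la\xi,S\ra=-\sum_jm_j\la X^j,J^j-\Gamma^j\ra-\beta\la\xi,S-\Sigma\ra .
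\]
Admissibility gives $D'\le C\delta_0$. With $\theta^j=J^j/|J^j|$, it also gives
\begin{equation}\label{coer}
\sum_j\int(1-X^j\cdot\theta^j)\,d|J^j|+\int\omega\,d|S|\le CD' .
\end{equation}
The first integrand is at least $\frac12|\theta^j-X^j|^2+c\dist(\cdot,\Gamma^j)^2$.

{\bf 1.} \emph{Structure of the vorticity.} By \cite[4.2.25]{Fe}, $J^j$ is a countable sum of closed Lipschitz curves whose lengths add up to its mass. Let $\gamma_*$ be one of them, of length $l$ and parametrized by arclength. Put $e=\int_0^l(1-X^j(\gamma_*)\cdot\gamma_*')$. The sum of the numbers $e$ is at most $CD'$. Fix a small $l_0>0$.

Suppose that $l\le l_0$. Then $|\la\alpha,\gamma_*\ra|\le\operatorname{Lip}(\alpha)\,l^2$ for every $\alpha$. Taking $\alpha=X^j$ gives $l\le2e$. Hence the sum of all these short loops has $\|\cdot\|_*$ norm at most $CD'^2$.

Suppose that $l>l_0$. We may choose the origin so that $\dist(\gamma_*(0),\Gamma^j)\le C\sqrt e$. Let $\gamma$ be the arclength parametrization of $\Gamma^j$ that starts at the nearest point, and let $L$ be its period. We have $\gamma'=X^j(\gamma)$, $\|\gamma_*'-X^j(\gamma_*)\|_{L^2}^2\le2e$ and $l\le C$. Gr\"onwall's inequality gives
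\[
\|\gamma_*-\gamma\|_{H^1(0,l)}\le C\sqrt e .
\]
Since $\gamma_*$ is closed and $\Gamma^j$ is embedded, $|l-pL|\le C\sqrt e$ for some integer $p\ge1$. Thus $\gamma_*$ is within $C\sqrt e$, in $\|\cdot\|_*$, of $p$ times a component of $\Gamma^j$.

The number of long loops is bounded, and $\|J^j-\Gamma^j\|_*\le\delta_0$. So for small $\delta_0$ there is exactly one long loop for each component of $\Gamma^j$, and it has $p=1$. Reparametrizing at constant speed, we write it as $\gamma+h$, with
\[
\|h\|_{H^1}\le C\sqrt{D'},\qquad\tau\cdot h(0)=0,\qquad|\tau+h'|\ \text{constant}.
\]

It follows that $\|J^j-\Gamma^j\|_*\le C\sqrt{D'}$. Moreover the long loops of $J^j$ miss the support of $X^{3-j}$, so $|D-D'|\le CD'^2$. For small $\delta_0$,
\begin{equation}\label{DD}
\tfrac12D'\le D\le\tfrac32D' .
\end{equation}
Finally, apply Stokes' theorem along the homotopy $\gamma+\lambda h$. For $\alpha\in C^{1,1}$ this gives
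\begin{equation}\label{exp}
\Big|\la\alpha,J^j-\Gamma^j\ra-\int_{\Gamma^j}\curl\alpha\cdot(h\times\tau)\Big|\le C\|\alpha\|_{C^{1,1}}\big(\|h\|_{L^2}\sqrt{D'}+D'^2\big).
\end{equation}

{\bf 2.} \emph{Proof of (i) and (ii).} Let $\zeta$ be smooth. The field $\zeta-\curl Y[\zeta]$ vanishes on $\Sigma$, and so
\begin{equation}\label{sto}
\la\zeta,S-\Sigma\ra=\sum_j\sigma_j\la Y[\zeta],J^j-\Gamma^j\ra+\la\zeta-\curl Y[\zeta],S\ra .
\end{equation}
We have $|\zeta-\curl Y[\zeta]|\le C\|\zeta\|_{C^3}\sqrt\omega$. Then (i) follows from Step 1, \eqref{coer} and the Cauchy--Schwarz inequality.

The hypothesis of (ii) means that $\dv\zeta=0$ on $\Sigma$, and that $m_j\curl\alpha+\sigma_j\zeta$ is parallel to $\tau$ on $\Gamma^j$. By Lemma \ref{L:ext}, the first condition improves the preceding bound to $|\zeta-\curl Y[\zeta]|\le C\|\zeta\|_{C^3}\,\omega$. By the second condition, the integral in \eqref{exp} vanishes for the field $m_j\alpha+\sigma_jY[\zeta]$. So (ii) follows from \eqref{sto}, \eqref{coer} and \eqref{exp}.

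{\bf 3.} \emph{An interpolation inequality.} We claim that for every $\eta>0$,
\begin{equation}\label{ehr}
\|h\|_{L^2}\le\eta\sqrt{D'}+C_\eta\big(\|J-\Gamma\|_{H^{-7}}+D'\big).
\end{equation}
Constancy of the speed gives $(\tau\cdot h)'=\kappa\cdot h-\frac12|h'|^2+\text{const}$. The constant is determined by integrating around the loop. Since $\tau\cdot h(0)=0$, we get $\|\tau\cdot h\|_{L^\infty}\le C(\|h\times\tau\|_{L^2}+D')$.

Expand $h\times\tau$ in Fourier series in a smooth normal frame. The modes of frequency above $N$ have $L^2$ norm at most $C\sqrt{D'}/N$. Each of the other coefficients has the form $\int B\cdot(h\times\tau)$ for a smooth normal field $B$. Such a field is the value on the curve of $\curl\alpha$, where $\alpha=fX^j$, the function $f$ is supported near the curve, and $f=0$ and $\nabla f=\tau\times B$ on the curve. By \eqref{exp} and the bound on short loops, the coefficient is at most $C_N(\|J-\Gamma\|_{H^{-7}}+D')$. Taking $N$ large proves \eqref{ehr}.

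{\bf 4.} \emph{Walls away from $\Sigma$.} Let $Y$ be as in Lemma \ref{L:fields}(b), and put $\xi'=\xi-\curl Y$. This Lipschitz field vanishes where $\dist(\cdot,\Sigma)\le2r_1$, for some fixed $r_1>0$. We claim that
\begin{equation}\label{far}
|\la\xi',S\ra|\le CD'^{3/2}.
\end{equation}
By \eqref{coer}, both $S$ and $\partial S$ have mass at most $CD'$ in $\{\dist(\cdot,\Sigma)>r_1\}$. By slicing, there is $r_2\in(r_1,2r_1)$ such that the restriction $S_1$ of $S$ to $\{\dist(\cdot,\Sigma)>r_2\}$ is an integral current, with mass and boundary mass at most $CD'$.

We apply the isoperimetric inequality for integral cycles of small mass \cite[4.4.2]{Fe} twice. First, $\partial S_1=\partial S_2$ with $S_2$ of mass at most $CD'^2$. Second, $S_1-S_2$ bounds a $3$-current of mass at most $CD'^{3/2}$. Since $\la\xi',S\ra=\la\xi',S_1\ra$, this proves \eqref{far}.

{\bf 5.} \emph{Proof of (iii).} Let $\alpha^j=m_jX^j+\sigma_j\beta Y-m_jZ$. Then
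\[
D'+\la Z,J-\Gamma\ra=-\sum_j\la\alpha^j,J^j-\Gamma^j\ra-\beta\la\xi',S\ra .
\]
The curve $\Gamma^j$ minimizes length minus the circulation of $X^j$. Its Euler--Lagrange equation says that $\curl X^j=\tau\times\kappa$ modulo $\tau$. Also $\curl Y=n$ and $\curl Z=V$ modulo $\tau$ on $\Gamma^j$. So by \eqref{law}, $\curl\alpha^j$ is parallel to $\tau$ on $\Gamma^j$.

Now \eqref{exp}, \eqref{ehr} and \eqref{far} give
\[
D'\le-\la Z,J-\Gamma\ra+C\eta D'+C_\eta\big(\|J-\Gamma\|_{H^{-7}}\sqrt{D'}+D'^{3/2}\big).
\]
Choose $\eta$ small, then $\delta_0$ small, and use Young's inequality. We obtain
\[
\tfrac34D'\le-\la Z,J-\Gamma\ra+\tfrac K2\|J-\Gamma\|_{H^{-7}}^2 .
\]
With \eqref{DD}, this is (iii). \qed

\section{Compactness in time}\label{S:time}

\begin{proof}[Proof of Proposition \ref{P:time}]
By \eqref{mom}, the maps $t\mapsto J_\ep(t)$ are uniformly Lipschitz in $H^{-7}$. By Proposition \ref{P:comp}, $J_\ep(t)$ is precompact for each $t$. The Arzel\`a--Ascoli theorem then gives $J_t$. The functions $\mu_\ep$, $M_\ep$ and $bq$ are bounded in $L^\infty_tL^1_x$, which gives the other limits.

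The identity $\mu_t(\T)=H$ follows from conservation of energy. The bounds on $M_t$ and $S_t$ follow from the corresponding pointwise bounds. Inequality \eqref{prod} follows from \eqref{SS} at each time and Fatou's lemma.

Fix $t<T_*$. Every cluster point $(J^1,J^2,S)$ of the vorticities and counterflow of $u_\ep(t)$ is admissible at time $t$, and its total vorticity is $J_t$. In particular $J_t$ is carried by an $\mathcal H^2$-null set. The current $S$ may depend on the cluster point, so we argue by convexity.

Let $\zeta_t$ be a continuous family of fields, uniformly Lipschitz in $x$, and let $f$ be bounded and measurable. Suppose that for every $t<T_*$, every cluster point satisfies
\begin{equation}\label{aff}
\la\zeta_t,S\ra\le f(t).
\end{equation}
Then $\limsup\la\zeta_t,S(u_\ep(t))\ra\le f(t)$. By \eqref{avg} and Fatou's lemma, $\la\zeta_t,S_t\ra\le f(t)$ for almost every $t<T_*$.

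Once $J=J_t$ is fixed, $D$ is affine in $S$. So the inequalities $D\ge0$, (ii) and (iii) are all of the form \eqref{aff}. The same is true of (i), after writing $2\sqrt D=\inf_{\lambda>0}(\lambda+D/\lambda)$ and using countable dense sets of numbers $\lambda$ and of test fields. This proves (b).

The bound $\la\curl\alpha,S\ra\le C\|\alpha\|_{C^0}$ is also of the form \eqref{aff}. Hence $S_t$ is a normal $2$-current for almost every $t<T_*$. It vanishes on $\mathcal H^2$-null sets, and so it is singular to $J_t$.
\end{proof}

\section{Existence of flows and of initial data}\label{S:ex}

This section proves Theorem \ref{T2}. It is not used in the proof of Theorem \ref{T1}.

\subsection{The flow}

Near $\Gamma^j_0$ choose tubular coordinates $(s,y)\in\Gamma_0^j\times\R^2$ in which $m_j$ times the volume form is $ds\wedge dy_1\wedge dy_2$. Any oriented tubular coordinates can be put in this form by changing $y_1$. Nearby edges are graphs $y(s)$.

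For small $y$, displace $\Sigma_0$ by the harmonic extension of the boundary displacement, plus a normal field that vanishes on the boundary. By strict stability and the implicit function theorem, there is a unique small such normal field for which the resulting film $\Sigma[y]$ is minimal. This film is embedded and strictly stable. With $\mathcal H(y)=H(\Sigma[y])$, the law \eqref{law2} becomes
\begin{equation}\label{ham}
\partial_ty=\mathbb J\nabla\mathcal H(y),\qquad\mathbb J(a_1,a_2)=(a_2,-a_1),
\end{equation}
where the gradient is taken in $L^2(ds)$. By the tame estimates for elliptic boundary value problems \cite[II.3.3]{Ha}, the map $\nabla\mathcal H$ is smooth and tame.

Along a smooth path $y(t)$, the Hessian $\mathcal L(t)=\mathcal H''(y(t))$ is symmetric on $L^2$. It has the form
\[
\mathcal Lv=-\partial_s(a\,\partial_sv)+\mathcal Bv ,
\]
where the positive definite matrix $a$ comes from the length. The variation of the conormal is expressed through the boundary gradient of a Jacobi field on $\Sigma[y]$. So $\mathcal B$ is built from multiplications, $\partial_s$ and the Dirichlet-to-Neumann map of the Jacobi operator, and it has order one.

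Write $\|\cdot\|_p$ for the $H^p(ds)$ norm and $|y|_p$ for the space-time $C^p$ norm. There is a fixed $p_0$ such that, as long as $|y|_{p_0}$ is bounded,
\[
\|\mathcal Bv\|_p+\|(\partial_t\mathcal B)v\|_p\le C_p\big(\|v\|_{p+1}+|y|_{p+p_0}\|v\|_1\big),\qquad p\ge0 .
\]

Consider the linearized equation $\partial_tv=\mathbb J\mathcal Lv+f$. Since $\mathbb J$ is skew,
\[
\frac d{dt}\la\mathcal Lv,v\ra=\la(\partial_t\mathcal L)v,v\ra+2\la\mathcal Lv,f\ra .
\]
This derivative and $\frac d{dt}\|v\|_0^2$ are both at most $C(\|v\|_1^2+\|f\|_1^2)$. For large $C_1$, the form $\la\mathcal Lv,v\ra+C_1\|v\|_0^2$ is equivalent to $\|v\|_1^2$. This gives an $H^1$ estimate.

The function $(\mathbb J\mathcal L)^pv$ solves the same equation with source $(\mathbb J\mathcal L)^pf+(\partial_t(\mathbb J\mathcal L)^p)v$, and the last operator has order $2p$. Ellipticity, interpolation and Gr\"onwall's inequality therefore give, after increasing $p_0$,
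\[
\sup_t\|v\|_{2p+1}\le C_p\big(N_{2p+1}+|y|_{2p+p_0}N_1\big),\qquad N_p:=\|v(0)\|_p+\sup_t\|f\|_p .
\]
Fourier truncation commutes with $\mathbb J$ and preserves both the symmetry of $\mathcal L$ and G\aa rding's inequality. So the same bounds hold for Galerkin approximations, which proves existence. Time derivatives are estimated from the equation.

Thus the derivative of the map $y\mapsto(\partial_ty-\mathbb J\nabla\mathcal H(y),\,y(0))$ has a tame inverse. By the Nash--Moser theorem \cite[III.1.1.1]{Ha}, this map is locally invertible in $C^\infty$.

Choose $\bar y$ with $\bar y(0)=0$ whose Taylor series at $t=0$ solves \eqref{ham}. Its residual $\bar f$ vanishes to infinite order at $t=0$. Extend $\bar f$ by zero to negative times. Then $\bar f(\cdot-T)\to\bar f$ in $C^\infty$ as $T\downarrow0$. For small $T$, the preimage of $(\bar f(\cdot-T),0)$ solves \eqref{ham} on $[0,T]$ with $y(0)=0$. \qed

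\subsection{The initial data}

Write $\Sigma=\Sigma_0$, $d_j=\dist(\cdot,\Gamma^j)$ and $d_0=\min(d_1,d_2)$. Let $\chi$ be a cutoff supported in $N_r$ and equal to $1$ in $N_{r/2}$. The function $\varphi=-\chi\arg(\rho+iz)$, with $\arg\in(-\pi,\pi)$, is smooth off $\Sigma$. It jumps by $-2\pi$ across $\Sigma$, and $|\nabla\varphi|\le1/d_0+C$. Here and below, $\nabla$ denotes the gradient away from $\Sigma$.

Since $\Gamma^2$ is null-homologous, there is a smooth circle-valued map $e^{i\vartheta}$ on $\T\setminus\Gamma^2$ that winds once around $\Gamma^2$. After modifying it in a thin tube, we may assume that $e^{i(\vartheta+\varphi)}$ extends smoothly across $\Gamma^2$.

Let $\Pi(z)=4\arctan e^z-2\pi1_{z>0}$ be the sine-Gordon kink. It satisfies $\Pi'=w(\Pi)=2/\cosh z$ for $z\ne0$. Take a cutoff $\chi_1$ equal to $1$ on $(-\infty,-\frac12]$ and to $0$ on $[0,\infty)$. Take a cutoff $\chi_2$ equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Set
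\[
\psi=\chi\,\chi_1(k\rho)\,\Pi(kz),\qquad f=\chi_2(kd_0)(\psi-\varphi).
\]
The jumps cancel, so $f$ is Lipschitz with $|\nabla f|\le Ck$. Define
\[
u^0_{\ep,1}=\min(d_1/\ep,1)\,e^{i(\vartheta+\varphi+f/m_1)},\qquad u^0_{\ep,2}=\min(d_2/\ep,1)\,e^{i(\vartheta-f/m_2)} .
\]

In $\{d_0\le2/k\}$ the phase gradients are at most $1/d_j+Ck$. So this region contributes at most $\pi\ell\sum m_j\mathcal H^1(\Gamma^j)+O(1)$ to $\pi\ell E_\ep$.

Outside this region the relative phase is $\psi$, and $m_1\nabla\theta_1+m_2\nabla\theta_2=O(1/d_0)$ does not involve $f$. The contribution there is at most
\[
\frac12\int\big(|\nabla\psi|^2+k^2w(\psi)^2\big)+O(\log k)=8k\,\mathcal H^2(\Sigma)+O(\log k).
\]
Hence $\limsup E_\ep(u^0_\ep)\le H(\Sigma)$.

Up to errors that vanish in $L^1$, the momenta $iu_j\cdot\nabla u_j$ equal the phase gradients. Their curls are $2\pi\Gamma^j$, and so $J(u^0_{\ep,j})\to\Gamma^j$ in $\|\cdot\|_*$. Their difference is $2\pi\Sigma$ plus the distributional gradient of $\varphi+f$. Since $\varphi+f\to0$ in $L^1$, we also have $S(u_\ep^0)\to\Sigma$ in $\|\cdot\|_*$. This proves \eqref{wp}. \qed

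\begin{thebibliography}{99}

\bibitem{ABO} G. Alberti, S. Baldo and G. Orlandi, \emph{Variational convergence for functionals of Ginzburg--Landau type}, Indiana Univ. Math. J. 54 (2005).

\bibitem{BCDP} R. Badal, M. Cicalese, L. De Luca and M. Ponsiglione, \emph{$\Gamma$-convergence analysis of a generalized $XY$ model: fractional vortices and string defects}, arXiv:1612.03128.

\bibitem{Bo} J. Bourgain, \emph{Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations I}, Geom. Funct. Anal. 3 (1993).

\bibitem{CMSW} G. Canevari, A. Majumdar, B. Stroffolini and Y. Wang, \emph{Two-dimensional ferronematics, canonical harmonic maps and minimal connections}, arXiv:2208.01586.

\bibitem{CJ} J. Colliander and R. L. Jerrard, \emph{Vortex dynamics for the Ginzburg--Landau--Schr\"odinger equation}, Internat. Math. Res. Notices (1998).

\bibitem{DJMW} M. del Pino, R. Juneman, M. Musso and J. Wei, \emph{On the vortex filament conjecture for the Gross--Pitaevskii equation}, arXiv:2609.13078.

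\bibitem{Fe} H. Federer, \emph{Geometric Measure Theory}, Springer, 1969.

\bibitem{FLS} J. Fischer, T. Laux and T. M. Simon, \emph{Convergence rates of the Allen--Cahn equation to mean curvature flow: a short proof based on relative entropies}, SIAM J. Math. Anal. 52 (2020).

\bibitem{GPSR} A. Gallem\'i, L. P. Pitaevskii, S. Stringari and A. Recati, \emph{Decay of the relative phase domain wall into confined vortex pairs: the case of a coherently coupled bosonic mixture}, arXiv:1906.06237.

\bibitem{GMM} M. Goldman, B. Merlet and V. Millot, \emph{A Ginzburg--Landau model with topologically induced free discontinuities}, arXiv:1711.08668.

\bibitem{Ha} R. S. Hamilton, \emph{The inverse function theorem of Nash and Moser}, Bull. Amer. Math. Soc. 7 (1982).

\bibitem{IK} K. Ihara and K. Kasamatsu, \emph{Transverse instability and disintegration of domain wall of relative phase in coherently coupled two-component Bose--Einstein condensates}, arXiv:1904.02380.

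\bibitem{Je} R. L. Jerrard, \emph{Vortex filament dynamics for Gross--Pitaevsky type equations}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 1 (2002).

\bibitem{JS15} R. L. Jerrard and D. Smets, \emph{On the motion of a curve by its binormal curvature}, J. Eur. Math. Soc. 17 (2015).

\bibitem{JS21} R. L. Jerrard and D. Smets, \emph{Dynamics of nearly parallel vortex filaments for the Gross--Pitaevskii equation}, Calc. Var. Partial Differential Equations 60 (2021).

\bibitem{JSo} R. L. Jerrard and H. M. Soner, \emph{The Jacobian and the Ginzburg--Landau energy}, Calc. Var. Partial Differential Equations 14 (2002).

\bibitem{LX} F.-H. Lin and J. X. Xin, \emph{On the incompressible fluid limit and the vortex motion law of the nonlinear Schr\"odinger equation}, Comm. Math. Phys. 200 (1999).

\bibitem{MW} J. Marsden and A. Weinstein, \emph{Coadjoint orbits, vortices, and Clebsch variables for incompressible fluids}, Phys. D 7 (1983).

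\bibitem{SaSe} E. Sandier and S. Serfaty, \emph{A product-estimate for Ginzburg--Landau and corollaries}, J. Funct. Anal. 211 (2004).

\bibitem{SoSt} D. T. Son and M. A. Stephanov, \emph{Domain walls of relative phase in two-component Bose--Einstein condensates}, Phys. Rev. A 65 (2002), 063621.

\bibitem{TPRS} M. Tylutki, L. P. Pitaevskii, A. Recati and S. Stringari, \emph{Confinement and precession of vortex pairs in coherently coupled Bose--Einstein condensates}, Phys. Rev. A 93 (2016), arXiv:1601.03695.

\bibitem{Yu} V. I. Yudovich, \emph{Non-stationary flows of an ideal incompressible fluid}, Zh. Vychisl. Mat. Mat. Fiz. 3 (1963).

\end{thebibliography}

\end{document}
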